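\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\newtheorem{pr}{Proposition}[section]
\newtheorem{tm}[pr]{Theorem}
\newtheorem{lm}[pr]{Lemma}
\newtheorem{cor}[pr]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[pr]{Remark}
\numberwithin{equation}{section}

\begin{document}

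\title{Observability of the Schr\"odinger equation\\ on compact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine from which regions the Schr\"odinger equation on a compact Riemannian symmetric space can be observed. For a continuous potential and a continuous weight $b\geq0$, observability holds in some time, or equivalently in every time, if and only if $b$ does not vanish identically on any maximal flat. This covers compact Lie groups, Grassmannians and products of spheres. The proof runs the cluster decomposition and the induction on dimension of Bourgain, Burq--Zhu and Le Balc'h--Yu on the lattice of spherical weights. On the torus this induction is made uniform by Galilean invariance, for which we construct an asymptotic substitute.
\end{abstract}

\section{Introduction}

An observability inequality bounds the mass of a Schr\"odinger wave by the part of it seen in a given region during a given time. To decide by a geometric condition which regions of a compact manifold have this property is a basic open problem in control theory; see the survey \cite{Lau14}. The answer is known for few manifolds. On a round sphere the region must essentially meet every geodesic, while on a flat torus any nonempty open set will do. We solve the problem for the class that has these two examples as its extreme cases, the compact symmetric spaces.

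\medskip

Let $M$ be a compact connected Riemannian symmetric space and $V\in C(M;\R)$. We study
\begin{equation}\label{eq:schro}
\left\{
\begin{array}{ll}
i\partial_tu=-\Delta u+Vu, & (t,x)\in\R\times M,\\
u(0,\cdot)=u_0\in L^2(M).
\end{array}
\right.
\end{equation}
A \emph{maximal flat} is a complete, connected, flat, totally geodesic submanifold of the largest possible dimension. This dimension $r$ is the \emph{rank} of $M$. The maximal flats are tori, and they are all congruent.

\begin{tm}\label{thm:main}
Let $b\in C(M;[0,\infty))$. The following statements are equivalent.
\begin{enumerate}[label=(\roman*)]
\item There is no maximal flat on which $b$ vanishes identically.
\item For every $T>0$ there is $C>0$ such that all solutions of \eqref{eq:schro} satisfy
\begin{equation}\label{eq:obs}
\|u_0\|_{L^2(M)}^2\leq C\int_0^T\!\!\int_M b(x)\,|u(t,x)|^2\,dx\,dt.
\end{equation}
\item Inequality \eqref{eq:obs} holds for some $T>0$ and some $C>0$.
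\end{enumerate}
\end{tm}

\begin{rmk}\label{rmk:open}
Let $\omega\subset M$ be open. If $\omega$ meets every maximal flat, then \eqref{eq:obs} holds for $b=1_\omega$ and every $T>0$. If $\overline\omega$ misses one maximal flat, then it fails for every $T$. Both claims follow by comparing $1_\omega$ with a continuous function.
\end{rmk}

\begin{rmk}
In a compact Lie group with a bi-invariant metric, the maximal flats are the cosets of the maximal tori. In $\mathbb S^{n_1}\times\dots\times\mathbb S^{n_r}$ they are the products of great circles. In the latter space, any neighbourhood of the product of the equators, a submanifold of codimension $r$, is therefore an observation set.
\end{rmk}

\paragraph*{Bibliographical comments on geometric conditions for observability.}

Lebeau \cite{Leb92} proved observability in any time under the geometric control condition (GCC), which asks that every geodesic meet the observation region. On Zoll manifolds, and in particular on symmetric spaces of compact type and rank one, this condition is essentially necessary; see Maci\`a \cite{Mac11} and Maci\`a--Rivi\`ere \cite{MR16}.

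On flat tori every nonempty open set is an observation set. For $V=0$ this is due to Jaffard \cite{Jaf90} and Komornik \cite{Kom92}. Potentials were added by Burq--Zworski \cite{BZ12} in dimension two and by Anantharaman--Maci\`a \cite{AM14} in all dimensions. Bourgain \cite{Bou14} introduced an approach through clusters of lattice points, which has its origin in work of Connes \cite{Con76} on eigenfunctions. Burq and Zhu \cite{BZ25} turned it into an induction over affine sublattices. Le Balc'h and Yu \cite{LBY26} made that induction quantitative: at each step, they move the remaining clusters to low frequency by a Galilean transform and absorb them by unique continuation.

Other settings in which GCC is known not to be necessary include integrable Hamiltonians on the torus \cite{AFM15}, the disc \cite{ALM16}, negatively curved surfaces \cite{Jin18,DJN22}, and sets of the form $\omega_1\times M_2$ in a product $M_1\times M_2$ \cite{BZ04,Mil05}. Clusters in the weight lattice of a compact Lie group have been used for other purposes, namely periodic solutions of nonlinear equations \cite{BP11} and the growth of Sobolev norms \cite{BL22}.

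\paragraph*{Comparison of the main result with the existing literature.}

In rank one the maximal flats are the geodesics, so (i) is GCC. On a torus the only maximal flat is $M$, so (i) says that $b\neq0$. Theorem \ref{thm:main} recovers these two known cases. We know of no earlier characterization on any other symmetric space, even for $V=0$ and $M=\mathbb S^2\times\mathbb S^2$ or $M=\mathrm{SU}(3)$.

On every non-flat space of rank $r\geq2$, condition (i) lies strictly between the two classical ones. A small ball misses some maximal flat. On the other hand, the complement of a sufficiently thin tube around a closed geodesic violates GCC and meets every maximal flat.

Unlike \cite{LBY26}, we obtain no bound for the constant in \eqref{eq:obs}, because the proof uses compactness. Remark \ref{rmk:open} also leaves undecided the open sets that miss a flat which their closure meets.

\paragraph*{Applications of the main result.}

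\begin{cor}
Let $\omega\subset M$ be an open set that meets every maximal flat.
\begin{enumerate}[label=(\alph*)]
\item For all $T>0$ and $\psi_0,\psi_1\in L^2(M)$ there is $h\in L^2((0,T)\times\omega)$ such that the solution of $i\partial_t\psi=(-\Delta+V)\psi+1_\omega h$ with $\psi(0)=\psi_0$ satisfies $\psi(T)=\psi_1$.
\item There is $c>0$ such that $\|\varphi\|_{L^2(\omega)}\geq c\|\varphi\|_{L^2(M)}$ for all eigenfunctions $\varphi$ of $-\Delta+V$.
\item If $a\in L^\infty(M)$ is nonnegative and $\inf_\omega a>0$, then the solutions of $\partial_t^2w-\Delta w+a\,\partial_tw=0$ satisfy $\|(\nabla w,\partial_tw)(t)\|_{L^2}\leq Ct^{-1/2}\|(w,\partial_tw)(0)\|_{H^2\times H^1}$.
\end{enumerate}
Moreover, the support of every weak limit of densities $|\varphi_j|^2dx$ of normalized eigenfunctions contains a maximal flat.
\end{cor}

Part (a) follows by the Hilbert Uniqueness Method \cite{Lau14}, part (b) by taking $u_0=\varphi$, and part (c) from \cite[Theorem 2.3]{AL14}. For the last statement, apply Theorem \ref{thm:main} with $b$ equal to the distance to the support. That statement is optimal for $V=0$, since the volume measure of any maximal flat is then such a limit by Lemma \ref{lem:conc}.

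\paragraph*{Strategy of the proof.}

The space $L^2(M)$ splits into irreducible representations indexed by lattice points in a Weyl chamber, and the eigenvalues of $-\Delta$ are given by a positive quadratic polynomial on this lattice. We follow the two-step scheme of \cite{BZ25,LBY26}. The first step is a weak observability estimate for data whose spectrum lies in an affine subspace (Proposition \ref{prop:weak}). Its remainder has spectrum in a ball of bounded radius, but the centre of this ball is arbitrary.

The second step absorbs the remainder, uniformly in the centre (Proposition \ref{prop:low}). This is the new difficulty, since no Galilean transform is available to move the ball to the origin. Suppose that the centre tends to infinity along a face of the chamber. We show that the equation is then asymptotically equivalent to a family of Schr\"odinger equations at \emph{bounded} frequency, posed on the translates of a totally geodesic submanifold $N$ determined by the face (Proposition \ref{prop:transfer}). Each translate of $N$ contains a maximal flat, so (i) allows us to conclude by unique continuation on it. The equivalence is given by a vector-valued version of the coherent state transform for compact groups \cite{Sim80}. The passage to the limit is in the spirit of the theory of limit operators \cite{RRS04}.

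\section{Preliminary tools}

All invariant measures on compact groups and their homogeneous spaces have mass one. Functions are identified with the corresponding multiplication operators.

\subsection{The lattice of spherical weights}

We refer to \cite{Hel78} for the structure theory. Write $M=G/K$, where $G$ is the identity component of the isometry group and $K$ is the stabilizer of a point $o$. Let $\fg=\fk\oplus\fp$ be the Cartan decomposition. Fix an $\Ad(G)$-invariant inner product on $\fg$ that satisfies $\fk\perp\fp$ and induces the metric. The group acts on functions by $\pi(g)f=f(g^{-1}\,\cdot)$.

Let $\fa\subset\fp$ be a maximal abelian subspace and put $F_0=\exp(\fa)o$. Then $\dim\fa=r$, and the maximal flats are the sets $gF_0$ with $g\in G$.

Extend $\fa$ to a maximal abelian subalgebra $\ft$ of $\fg$. We view weights and roots as elements of $\ft$, so that $v$ has weight $\beta$ if $\pi(X)v=i\ip\beta Xv$ for $X\in\ft$. The \emph{restricted roots} are the nonzero orthogonal projections of the roots to $\fa$. We choose the positive roots so that their nonzero projections form a positive system of restricted roots. The closed Weyl chamber $\fa^+$ is then contained in the closed Weyl chamber of $\ft$. Let $\delta$ be half the sum of the positive roots and $\rho$ its projection to $\fa$. Set
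\[
\Lambda=\{\nu\in\fa:\ \ip\nu X\in2\pi\Z\ \text{ for all }X\in\fa\text{ with }\exp X\in K\},\qquad \Lambda^+=\Lambda\cap\fa^+ .
\]
We use three classical facts. They hold for every symmetric pair with $G$ compact and connected, whether or not the action is effective.

\begin{enumerate}[label=(F\arabic*)]
\item (Cartan--Helgason theorem; \cite[Ch.~V, Theorem 4.1]{Hel84} and \cite[Ch.~II]{Tak94}.) The set $\Lambda$ is a lattice of full rank in $\fa$, and $\ip\nu\alpha/|\alpha|^2\in\Z$ for $\nu\in\Lambda$ and every restricted root $\alpha$. One has
\[
L^2(M)=\bigoplus_{\nu\in\Lambda^+}\cH_\nu,\qquad -\Delta|_{\cH_\nu}=E(\nu):=|\nu+\rho|^2-|\rho|^2,
\]
where $\cH_\nu$ is irreducible with highest weight $\nu$. It contains a unique highest weight vector $e_\nu$ with $e_\nu(o)=1$. Consequently $e_\nu e_{\nu'}=e_{\nu+\nu'}$.

\item If $f\in\cH_\kappa$, then $f\cH_\nu\subset\bigoplus_{|\nu'-\nu|\leq|\kappa|}\cH_{\nu'}$. Indeed, every highest weight in $\cH_\kappa\otimes\cH_\nu$ is the sum of $\nu$ and a weight of $\cH_\kappa$.

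\item With $d_\nu=\dim\cH_\nu$, one has
\[
\|e_\nu\|_{L^2}^{-2}=d_\nu\prod_\alpha c_\alpha\big(\ip{\nu+\rho}\alpha\big).
\]
The product is over the indivisible positive restricted roots. Each $c_\alpha$ is positive on $(0,\infty)$, and $c_\alpha(s)$ is asymptotic to a constant times a power of $s$ as $s\to\infty$.
\end{enumerate}
To obtain (F3), let $v_\nu$ and $v_K$ be a highest weight vector and a $K$-fixed vector of $\cH_\nu$, both of norm one. Schur orthogonality gives $\|e_\nu\|^{-2}=d_\nu|\ip{v_\nu}{v_K}|^2$. The number $|\ip{v_\nu}{v_K}|^2$ is the coefficient of the leading exponential in the spherical function, that is, Harish-Chandra's $c$-function at $\nu+\rho$. The product formula is that of Gindikin and Karpelevich \cite[Ch.~IV, Theorem 6.14]{Hel84}, and the asymptotics follow from Stirling's formula.

We write $\Pi_\nu$ for the orthogonal projection onto $\cH_\nu$, and $\Pi_S=\sum_{\nu\in S\cap\Lambda^+}\Pi_\nu$ for $S\subset\fa$. We say that $u$ has \emph{spectrum in} $S$ if $u=\Pi_Su$, and that $u$ is \emph{band-limited} if it has spectrum in a finite set. Band-limited functions are dense in $C(M)$.

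\subsection{From the observation to band-limited operators}\label{sec:dyson}

Fix $T>0$, and multiply $b$ by a constant so that $Tb\leq1$. Let $A$ be a self-adjoint operator on the $L^2$ space of a compact manifold, and let $W$ and $c$ be real continuous functions. We define the Gramian
\[
\cG[A,W,c]=\int_0^Te^{it(A+W)}\,c\,e^{-it(A+W)}\,dt,\qquad\text{and set}\quad\cG=\cG[-\Delta,V,b].
\]
Then $0\leq\cG\leq1$, and \eqref{eq:obs} says that $\cG\geq1/C$.

Put $f^A(t)=e^{itA}fe^{-itA}$. A \emph{monomial} is an operator of the form
\begin{equation}\label{eq:mono}
\int_{\cS}f_1^A(t_1)\cdots f_m^A(t_m)\,dt_1\cdots dt_m,\qquad\cS\subset[0,T]^m\text{ measurable}.
\end{equation}
Its norm is at most $|\cS|\prod_j\|f_j\|_\infty$. Inserting the Dyson series
\[
e^{itA}e^{-it(A+W)}=\sum_{q\geq0}(-i)^q\int_{0<t_q<\dots<t_1<t}W^A(t_1)\cdots W^A(t_q)\,dt_1\cdots dt_q
\]
writes $\cG[A,W,c]$ as a norm convergent series of monomials in $W$ and $c$. The coefficients and the sets $\cS$ do not depend on $(A,W,c)$. This has two consequences.
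\begin{enumerate}[label=(D\arabic*)]
\item The map $(W,c)\mapsto\cG[A,W,c]$ is continuous from the uniform norm to the operator norm, uniformly in $A$.
\item Each power of $\cG[A,W,c]$ is a norm limit of finite linear combinations of monomials with band-limited $f_j$. The error is controlled by the order of truncation and by the uniform distance from $W$ and $c$ to their band-limited approximations, independently of $A$. This distance does not increase when the functions are translated, restricted to a submanifold or averaged.
\end{enumerate}

For $R>0$ and $\nu,\nu'\in\Lambda^+$, write
\[
\nu\sim_R\nu'\quad\text{if}\quad|\nu-\nu'|\leq R\ \text{ and }\ |E(\nu)-E(\nu')|\leq R.
\]

\begin{lm}\label{lem:band}
For every $\eps>0$ there are $R>0$ and a bounded operator $\cG'$ such that $\|\cG-\cG'\|\leq\eps$ and $\Pi_{\nu'}\cG'\Pi_\nu=0$ unless $\nu\sim_R\nu'$.
\end{lm}

\begin{proof}
By (D2), it suffices to approximate in this way a monomial $B$ with $A=-\Delta$ and band-limited $f_j$. We have
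\[
\Pi_{\nu_0}B\,\Pi_{\nu_m}=\sum_{\nu_1,\dots,\nu_{m-1}}\Big(\int_\cS e^{i\sum_jt_j(E(\nu_{j-1})-E(\nu_j))}\,dt\Big)\,\Pi_{\nu_0}f_1\Pi_{\nu_1}\cdots f_m\Pi_{\nu_m}.
\]
By (F2), the number of nonzero terms is bounded, and all terms vanish when $|\nu_0-\nu_m|$ exceeds some $R_0$. If $|E(\nu_0)-E(\nu_m)|>R$, then in each term some $|E(\nu_{j-1})-E(\nu_j)|$ exceeds $R/m$. By the Riemann--Lebesgue lemma, the norms of these blocks tend to zero uniformly as $R\to\infty$. Each row and column of $B$ has a bounded number of nonzero blocks. Schur's test therefore shows that deleting these blocks changes $B$ by an operator whose norm tends to zero.
\end{proof}

\subsection{Concentration of highest weight functions}

Let $\Theta$ be a set of simple restricted roots. Define
\[
\fa_\Theta=\{X\in\fa:\ip\alpha X=0\text{ for all }\alpha\in\Theta\},\qquad L=\text{centralizer of }\fa_\Theta\text{ in }G,\qquad N=L\cdot o.
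\]
The group $L$ is connected, and $N$ is a compact connected totally geodesic submanifold with
\begin{equation}\label{eq:FinN}
F_0\subset N,\qquad\text{and }N=F_0\text{ if }\Theta=\emptyset.
\end{equation}
The symmetric pair $(L,L\cap K)$ has the same $\fa$ and $\Lambda$ as $(G,K)$, and its simple restricted roots are the elements of $\Theta$. Hence (F1) gives
\[
L^2(N)=\bigoplus_{\nu\in\Lambda_\Theta^+}\cH^N_\nu,\qquad\Lambda_\Theta^+=\{\nu\in\Lambda:\ip\nu\alpha\geq0\text{ for all }\alpha\in\Theta\}.
\]
Here $-\Delta_N=|\nu|^2+2\ip\nu{\rho_N}$ on $\cH_\nu^N$, and $\rho-\rho_N\in\fa_\Theta$. The spectral projections on $N$ are denoted by $\Pi^N_S$.

For $\lambda\in\Lambda^+$, let $W_\lambda\subset\cH_\lambda$ be the span of $\pi(L)e_\lambda$. It is an irreducible $L$-module of highest weight $\lambda$. Restriction to $N$ is $L$-equivariant and does not annihilate $e_\lambda$. It therefore maps $W_\lambda$ onto $\cH_\lambda^N$, as a positive multiple of a unitary map.

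If $\mu\in\Lambda^+\cap\fa_\Theta$, then $W_\mu$ is one-dimensional. Thus $|e_\mu|$ is $L$-invariant and equal to $1$ on $N$. Multiplication by $e_\mu|_N$ maps $\cH^N_\nu$ unitarily onto $\cH^N_{\mu+\nu}$.

Call a positive root, or a positive restricted root, \emph{exterior} if it is not orthogonal to $\fa_\Theta$. Weyl's dimension formula gives
\[
D(\lambda):=\frac{d_\lambda}{\dim W_\lambda}=\prod_{\beta\text{ exterior root}}\frac{\ip{\lambda+\delta}\beta}{\ip\delta\beta}.
\]
We say that a sequence $\mu_n\in\Lambda^+\cap\fa_\Theta$ is \emph{$\Theta$-divergent} if $\ip{\mu_n}\alpha\to\infty$ for every simple restricted root $\alpha\notin\Theta$. In that case $\ip{\mu_n}\beta\to\infty$ for every exterior $\beta$. For each fixed $\nu\in\Lambda_\Theta^+$, we then have $\mu_n+\nu\in\Lambda^+$ for large $n$, and
\begin{equation}\label{eq:Dratio}
D(\mu_n+\nu)/D(\mu_n)\longrightarrow1 .
\end{equation}

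\begin{lm}\label{lem:conc}
If $(\mu_n)$ is $\Theta$-divergent, then the probability measures $m_n=|e_{\mu_n}|^2dx/\|e_{\mu_n}\|^2$ converge weakly to the normalized volume measure of $N$.
\end{lm}

\begin{proof}
By the integrality in (F1), the subspace $\fa_\Theta$ is spanned by vectors of $\Lambda$. We may therefore fix $\kappa\in\Lambda^+\cap\fa_\Theta$ with $\ip\kappa\alpha>0$ for all simple $\alpha\notin\Theta$. The centralizer of $\kappa$ in $G$ is connected and has the same Lie algebra $\fl$ as $L$, so it equals $L$.

\medskip

\emph{Step 1: $|e_\kappa|<1$ outside $N$.} Facts of this type go back to Clerc \cite{Cle88}; we include a proof. Let $x=go$ be a point where $|e_\kappa|$ is maximal. The linear form
\[
\ell(X)=-i\,(\pi(X)e_\kappa)(x)/e_\kappa(x)
\]
is real on $\fg$, because $x$ is a critical point of $|e_\kappa|$. Write $\fg_{\mathbb C}=\fl_{\mathbb C}\oplus\fn\oplus\overline\fn$, where $\fn$ is the sum of the root spaces of the exterior roots. Since $e_\kappa$ is a highest weight vector, $\ell$ vanishes on $\fn$, and hence on $\overline\fn$. On $\fl$ it equals $\ip\kappa\cdot$. Thus $\ell=\ip\kappa\cdot$ on $\fg$.

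The form $\ell$ also vanishes on the isotropy algebra $\Ad(g)\fk$ of $x$. It follows that $\Ad(g^{-1})\kappa\in\fp$. Choose $k\in K$ with $\Ad((gk)^{-1})\kappa\in\fa^+$. The closed chamber of $\ft$ contains $\fa^+$ and meets each adjoint orbit once, so $\Ad((gk)^{-1})\kappa=\kappa$. Therefore $gk\in L$ and $x\in N$. Since $|e_\kappa|=1$ on $N$, the claim follows.

\medskip

\emph{Step 2: Passage to the limit.} We have
\[
\int_M|e_\kappa|^2\,dm_n=\frac{\|e_{\mu_n+\kappa}\|^2}{\|e_{\mu_n}\|^2}\longrightarrow1 .
\]
Indeed, use (F3). The ratio $d_{\mu_n+\kappa}/d_{\mu_n}$ tends to $1$ by \eqref{eq:Dratio}. If $\alpha$ is not exterior, the factor $c_\alpha$ takes the same value for $\mu_n$ and $\mu_n+\kappa$. If $\alpha$ is exterior, the ratio of the two values tends to $1$.

By Step 1, every weak limit of $(m_n)$ is supported in $N$. It is also $L$-invariant, so it is the normalized volume measure of $N$.
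\end{proof}

\subsection{An asymptotic Galilean transform}

Fix $\Theta$ and a $\Theta$-divergent sequence $(\mu_n)$. We define a partial isometry $J_n:L^2(N)\to L^2(M)$ as follows. On $\cH^N_\nu$ it vanishes if $\mu_n+\nu\notin\Lambda^+$. Otherwise it is the unitary map from $\cH^N_\nu$ onto $W_{\mu_n+\nu}$ for which $(J_n\phi)|_N$ is a positive multiple of $e_{\mu_n}\phi$. When $M$ is a torus, $N=M$ and $J_n$ is multiplication by a character, as in the usual Galilean transform.

For $\xi\in\fa_\Theta$, consider the operator
\[
A_\xi=-\Delta_N-2i\pi(\xi)\quad\text{on }L^2(N).
\]
Since $\xi$ is central in $\fl$, this operator acts on $\cH^N_\nu$ as the scalar $|\nu|^2+2\ip\nu{\rho_N+\xi}$. Expanding $E(\mu_n+\nu)$ gives the exact relation
\begin{equation}\label{eq:intertw}
e^{it\Delta}J_n=e^{-itE(\mu_n)}\,J_n\,e^{-itA_{\xi_n}},\qquad\xi_n:=\mu_n+\rho-\rho_N\in\fa_\Theta .
\end{equation}
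Multiplication operators are intertwined only in the limit.

\begin{lm}\label{lem:J}
If $f$ is band-limited on $M$ and $\phi$ is band-limited on $N$, then
\[
\|fJ_n\phi-J_n(f|_N\,\phi)\|\longrightarrow0 .
\]
\end{lm}

\begin{proof}
We first show that for $h\in C(M)$ and band-limited $\phi,\psi$,
\begin{equation}\label{eq:Jweak}
\ip{hJ_n\phi}{J_n\psi}\longrightarrow\int_Nh\,\phi\,\overline\psi .
\end{equation}
We may assume that $\phi\in\cH^N_\nu$ and $\psi\in\cH^N_{\nu'}$ are nonzero. Fix $\kappa\in\Lambda^+\cap\fa_\Theta$ such that $\kappa+\nu$ and $\kappa+\nu'$ belong to $\Lambda^+$. After discarding finitely many terms, $\mu_n'=\mu_n-\kappa$ is again $\Theta$-divergent.

Let $\tilde\phi\in W_{\kappa+\nu}$ be the function whose restriction to $N$ is $e_\kappa\phi$, and put $\phi_n=\tilde\phi\,e_{\mu_n'}/\|e_{\mu_n'}\|$. Since $e_{\kappa+\nu}e_{\mu_n'}=e_{\mu_n+\nu}$ and $e_{\mu_n'}$ is an eigenvector of $L$, we have $\phi_n\in W_{\mu_n+\nu}$. Its restriction to $N$ is a positive multiple of $e_{\mu_n}\phi$. Hence $\phi_n=s_nJ_n\phi$ with $s_n>0$.

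Define $\psi_n$ in the same way. Lemma \ref{lem:conc} and the identity $|e_\kappa|=1$ on $N$ give $\ip{h\phi_n}{\psi_n}\to\int_Nh\phi\overline\psi$. The case $h=1$, $\psi=\phi$ shows that $s_n\to1$, and \eqref{eq:Jweak} follows.

The function $f|_N\phi$ is band-limited on $N$. By \eqref{eq:Jweak}, each of
\[
\|fJ_n\phi\|^2,\qquad\|J_n(f|_N\phi)\|^2,\qquad\ip{fJ_n\phi}{J_n(f|_N\phi)}
\]
tends to $\|f|_N\phi\|^2$. Expanding the square proves the lemma.
\end{proof}

The range of $J_n$ contains only a small part of each $\cH_\lambda$. To reach all of $L^2(M)$ we use its translates. Define $\cT_n:L^2(M)\to L^2(G;L^2(N))$ by
\[
(\cT_nu)(g)=\sum_{\lambda\in\Lambda^+}D(\lambda)^{1/2}\,J_n^*\,\pi(g)^{-1}\Pi_\lambda u .
\]
For a linear map $B$ from $\cH_\lambda$ to a Hilbert space and $u\in\cH_\lambda$, Schur orthogonality gives
\begin{equation}\label{eq:schur}
\int_G\|B\pi(g)^{-1}u\|^2\,dg=d_\lambda^{-1}\|B\|_{\mathrm{HS}}^2\|u\|^2 .
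\end{equation}
Taking $B=J_n^*|_{\cH_\lambda}$ shows that $\cT_n$ is an isometry. It maps functions with spectrum in $\mu_n+S$ to functions with values in the range of $\Pi_S^N$.

For $f\in C(M)$ and $g\in G$, let $f_g\in C(N)$ be given by $f_g(y)=f(gy)$. Set
\[
\cG_{g,\xi}=\cG[A_\xi,V_g,b_g],\qquad(\mathbf G_nw)(g)=\cG_{g,\xi_n}w(g)\quad\text{for }w\in L^2(G;L^2(N)).
\]

\begin{pr}\label{prop:transfer}
For every finite set $S\subset\Lambda$ and every integer $k\geq0$,
\begin{align}
\big\|(\cG J_n-J_n\cG_{\mathrm{id},\xi_n})\Pi_S^N\big\|&\longrightarrow0,\label{eq:transJ}\\
\big\|(\cT_n\cG^k-\mathbf G_n^k\cT_n)\Pi_{\mu_n+S}\big\|&\longrightarrow0.\label{eq:transT}
\end{align}
\end{pr}

\begin{proof}
\emph{Step 1: Multiplication operators.} Let $f$ be band-limited on $M$, and put $(\mathbf fw)(g)=f_gw(g)$. We claim that
\begin{equation}\label{eq:multT}
\big\|(\cT_nf-\mathbf f\,\cT_n)\Pi_{\mu_n+S}\big\|\longrightarrow0 .
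\end{equation}
It suffices to treat $S=\{\nu\}$ with $\nu\in\Lambda_\Theta^+$. Put $\lambda=\mu_n+\nu$. We can write $f(g\,\cdot)=\sum_jc_j(g)h_j$, with finitely many band-limited functions $h_j$ on $M$ and bounded coefficients $c_j$. Let
\[
B_{n,j}=\big(J_n^*h_j-h_j|_N\,J_n^*\big)\Pi_\lambda .
\]
By (F2), applied on $M$ and on $N$, the range of $B_{n,j}$ lies in a finite-dimensional space of band-limited functions that does not depend on $n$. On this space the adjoint $B_{n,j}^*=\Pi_\lambda(\overline h_jJ_n-J_n\overline h_j|_N)$ tends to zero by Lemma \ref{lem:J}. Hence $\|B_{n,j}\|_{\mathrm{HS}}\to0$.

Let $u\in\cH_\lambda$ have norm one. The spectrum of $fu$ lies within a bounded distance of $\lambda$. By \eqref{eq:Dratio}, we may replace all the weights in the definition of $\cT_n(fu)$ by $D(\lambda)^{1/2}$, with an error in $L^2(G;L^2(N))$ that is $o(1)$ uniformly in $u$. Up to this error,
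\[
(\cT_nfu-\mathbf f\,\cT_nu)(g)=D(\lambda)^{1/2}\sum_jc_j(g)\,B_{n,j}\,\pi(g)^{-1}u .
\]
By \eqref{eq:schur} and the inequality $D(\lambda)\leq d_\lambda$, the squared norm of the right side is at most $C\sum_j\|B_{n,j}\|_{\mathrm{HS}}^2$. This proves \eqref{eq:multT}.

\medskip

\emph{Step 2: Monomials.} By \eqref{eq:intertw}, we have $\cT_ne^{it\Delta}=e^{-itE(\mu_n)}e^{-itA_{\xi_n}}\cT_n$. The scalar factor cancels under conjugation, and $e^{it\Delta}$ commutes with $\Pi_{\mu_n+S}$. Therefore \eqref{eq:multT} remains true, uniformly in $t$, if $f$ is replaced by $f^{-\Delta}(t)$ and $f_g$ by $(f_g)^{A_{\xi_n}}(t)$.

Each such factor enlarges $S$ by a bounded amount, by (F2). A telescoping sum gives the same conclusion for finite products of these factors, and integration gives it for monomials. Then (D2) yields \eqref{eq:transT}. The same argument, with Lemma \ref{lem:J} in place of \eqref{eq:multT}, yields \eqref{eq:transJ}.
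\end{proof}

\subsection{The cluster decomposition}

Let $\Gamma\subset\fa$ be an affine subspace, and let $z_\Gamma$ be its point closest to $-\rho$. The \emph{$R$-clusters} of $\Gamma$ are the connected components of $\Gamma\cap\Lambda^+$ for the relation $\sim_R$. The next lemma is a qualitative form, for an arbitrary lattice, of \cite[Lemmas 3.3 and 3.4]{BZ25}.

\begin{lm}\label{lem:cluster}
For every $R>0$ there is $R'>0$ with the following property. For every affine subspace $\Gamma$, each $R$-cluster of $\Gamma$ is contained either in a proper affine subspace of $\Gamma$ or in the ball $B(z_\Gamma,R')$.
\end{lm}

\begin{proof}
A \emph{chain} consists of a vector $\zeta\in\fa$ and a finite or infinite sequence of distinct points $\sigma_0=0,\sigma_1,\dots$ of $\Lambda$ such that
\[
|\sigma_{j+1}-\sigma_j|\leq R,\qquad\big||\zeta+\sigma_{j+1}|^2-|\zeta+\sigma_j|^2\big|\leq R .
\]
We first show that the lengths of chains are bounded.

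Consider chains $(\zeta_n,\sigma^n)$ whose lengths are infinite or tend to infinity. Along a subsequence, each $\sigma_j^n$ is eventually equal to some $\sigma_j$. Let $Y$ be the span of the $\sigma_j$. Since $|2\ip{\zeta_n}{\sigma_j}+|\sigma_j|^2|\leq jR$ for large $n$, the projections of the $\zeta_n$ to $Y$ are bounded along this subsequence. Any of their limit points forms an infinite chain with $(\sigma_j)$.

If the lengths were unbounded, we could thus choose an infinite chain $(\zeta,\sigma)$ whose span $Y$ has minimal dimension. Apply the previous paragraph to its tails $(\zeta+\sigma_n,(\sigma_{n+j}-\sigma_n)_j)$. The resulting infinite chain lies in $Y$, so it spans $Y$ by minimality. Hence the projections of $\zeta+\sigma_n$ to $Y$ are bounded along a subsequence. This is impossible, because the $\sigma_n$ are distinct lattice points of $Y$.

Let $\ell$ be a bound for the lengths. An injective path $\nu_0\sim_R\nu_1\sim_R\cdots$ gives a chain with $\zeta=\nu_0+\rho$ and $\sigma_j=\nu_j-\nu_0$. So if $\nu$ and $\nu+\sigma$ belong to the same cluster, then
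\[
|\sigma|\leq\ell R,\qquad\big|2\ip{\nu+\rho}\sigma+|\sigma|^2\big|\leq\ell R .
\]
Suppose that the cluster lies in no proper affine subspace of $\Gamma$. For each of its points $\nu$, these vectors $\sigma$ then span the direction of $\Gamma$. They belong to a finite set that depends only on $R$. The projection of $\nu+\rho$ to the direction of $\Gamma$ is therefore bounded in terms of $R$, and this projection is $\nu-z_\Gamma$.
\end{proof}

\section{Observability for the Schr\"odinger equation}

For $0\leq s\leq r$, let $\gamma_s$ be the infimum of $\ip{\cG u}u$ over all unit vectors $u$ with spectrum in some affine subspace of dimension at most $s$. Inequality \eqref{eq:obs} is the statement $\gamma_r>0$.

\subsection{Weak observability}

\begin{pr}\label{prop:weak}
Let $1\leq s\leq r$, and suppose that $\gamma_{s-1}>0$. There is $R'>0$ such that, for every affine subspace $\Gamma$ of dimension $s$ and every $u$ with spectrum in $\Gamma$,
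\begin{equation}\label{eq:weak}
\|u\|^2\leq\frac2{\gamma_{s-1}}\ip{\cG u}u+2\|\Pi_{B(z_\Gamma,R')}u\|^2 .
\end{equation}
\end{pr}

\begin{proof}
Take $R$ and $\cG'$ from Lemma \ref{lem:band} with $\eps=\gamma_{s-1}/4$, and take $R'$ from Lemma \ref{lem:cluster}. Write $u=\sum_Qu_Q$, where $u_Q=\Pi_Qu$ and $Q$ runs over the $R$-clusters of $\Gamma$. Since $\ip{\cG'u_Q}{u_{Q'}}=0$ for $Q\neq Q'$, we obtain
\[
\ip{\cG u}u\geq\sum_Q\ip{\cG u_Q}{u_Q}-2\eps\|u\|^2 .
\]
All terms of the sum are nonnegative. A cluster that is not contained in $B(z_\Gamma,R')$ lies in an affine subspace of dimension at most $s-1$, so it contributes at least $\gamma_{s-1}\|u_Q\|^2$. Consequently
\[
\ip{\cG u}u\geq\gamma_{s-1}\big(\|u\|^2-\|\Pi_{B(z_\Gamma,R')}u\|^2\big)-\frac{\gamma_{s-1}}2\|u\|^2,
\]
which is \eqref{eq:weak}.
\end{proof}

\subsection{Low-frequency part}

The remainder in \eqref{eq:weak} becomes a low-frequency term after the transform $\cT_n$. The resulting equations on $N$ contain the drift $\xi_n$, which may be unbounded, and we deal with it first.

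\subsubsection{Averaging and unique continuation on $N$}

The torus $Z=\exp\fa_\Theta$ is central in $L$ and acts on $N$ by isometries. We identify its characters with a lattice $\widehat Z\subset\fa_\Theta$.

\begin{lm}\label{lem:avg}
Let $(\xi_n)$ be a sequence in $\fa_\Theta$. There are a subsequence, a vector $\xi\in\fa_\Theta$ and a closed subgroup $Z'\subset Z$ such that, for all real $W,c\in C(N)$,
\[
\cG[A_{\xi_n},W,c]\longrightarrow\cG[A_\xi,W^\sharp,c^\sharp]\quad\text{strongly}.
\]
Here $f^\sharp$ denotes the average of $f$ under $Z'$.
\end{lm}

\begin{proof}
Pass to a subsequence along which, for every $\chi\in\widehat Z$, either $\ip\chi{\xi_n}$ converges or its absolute value tends to infinity. The characters of the first kind form a subgroup $\widehat Z_0$. The limit is additive on $\widehat Z_0$, so it equals $\ip\chi\xi$ for some $\xi\in\fa_\Theta$. Let $Z'$ be the annihilator of $\widehat Z_0$.

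By (D2), it suffices to consider a monomial with band-limited $f_j$. Decomposing under $Z$, we may assume that each $f_j$ has a weight $\chi_j\in\widehat Z$. Then
\[
f_j^{A_{\xi_n}}(t)=e^{2it\ip{\chi_j}{\xi_n}}f_j^{A_0}(t).
\]
If all the $\chi_j$ belong to $\widehat Z_0$, then $f_j^\sharp=f_j$, and the monomial converges to the corresponding one for $A_\xi$. Otherwise some $f_j^\sharp$ is zero. In that case the monomial, applied to a fixed vector, tends to zero by the Riemann--Lebesgue lemma.
\end{proof}

\begin{lm}\label{lem:ucp}
Let $\xi\in\fa_\Theta$, and let $W,c\in C(N)$ be real, with $c\geq0$ and $c\neq0$. Then $\cG[A_\xi,W,c]$ is injective.
\end{lm}

\begin{proof}
The operator $H=A_\xi+W$ is self-adjoint and bounded below, and it has compact resolvent. Let $U=\{c>0\}$, and let $w$ belong to the kernel of the Gramian. Then $t\mapsto1_Ue^{-itH}w$ vanishes on $(0,T)$. This function is holomorphic in the lower half-plane and continuous up to the real axis, so it vanishes identically.

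Multiplying by $e^{it\tau}$ and averaging over long time intervals, we find that the component $w_\tau$ of $w$ in each eigenspace $\ker(H-\tau)$ vanishes on $U$. It satisfies $|\Delta_Nw_\tau|\leq C(|w_\tau|+|\nabla w_\tau|)$ on the connected manifold $N$. Aronszajn's unique continuation theorem \cite{Aro57} gives $w_\tau=0$.
\end{proof}

\subsubsection{Uniform unique continuation on $M$}

\begin{pr}\label{prop:low}
Assume condition (i) of Theorem \ref{thm:main}. For all $R,\eps>0$ there is $C>0$ such that
\begin{equation}\label{eq:low}
\|\Pi_{B(z,R)}u\|^2\leq\eps\|u\|^2+C\ip{\cG u}u\qquad\text{for all }z\in\fa,\ u\in L^2(M).
\end{equation}
\end{pr}

\begin{proof}
Put $P=1-\cG$, so that $0\leq P\leq1$. We have $\|(1-P^k)u\|\leq k\|\cG u\|\leq k\ip{\cG u}u^{1/2}$, and hence
\[
\|\Pi_{B(z,R)}u\|\leq\|P^k\Pi_{B(z,R)}\|\,\|u\|+k\ip{\cG u}u^{1/2}.
\]
It is therefore enough to prove that $\sup_z\|P^k\Pi_{B(z,R)}\|\to0$ as $k\to\infty$. This quantity is nonincreasing in $k$. If the claim fails, there are $\eta>0$ and $z_n\in\fa$ such that
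\begin{equation}\label{eq:contra}
\|P^k\Pi_{B(z_n,R)}\|\geq\eta\qquad\text{whenever }n\geq k .
\end{equation}

\emph{Step 1: Choice of the face.} Choose $\lambda_n\in\Lambda^+\cap B(z_n,R)$. For each simple restricted root $\alpha$, the numbers $\ip{\lambda_n}\alpha/|\alpha|^2$ are nonnegative integers. After passing to a subsequence, each of these sequences is either constant or tends to infinity. Let $\Theta$ be the set of $\alpha$ for which it is constant.

After discarding finitely many terms, $\mu_n=\lambda_n-\lambda_1$ is $\Theta$-divergent. Moreover $B(z_n,R)\cap\Lambda\subset\mu_n+S$, where $S=\Lambda\cap B(\lambda_1,2R)$ is a fixed finite set.

\medskip

\emph{Step 2: Transfer to $N$.} Since $\cT_n$ is an isometry, \eqref{eq:transT} and \eqref{eq:contra} give, for every $k$,
\[
\liminf_{n\to\infty}\ \sup_{g\in G}\big\|(1-\cG_{g,\xi_n})^k\,\Pi_S^N\big\|\geq\eta .
\]
Apply Lemma \ref{lem:avg} to $(\xi_n)$, and put $\cG_g^\infty=\cG[A_\xi,V_g^\sharp,b_g^\sharp]$. For each $g$, the operators $(1-\cG_{g,\xi_n})^k$ converge strongly to $(1-\cG_g^\infty)^k$. Since $\Pi^N_S$ has finite rank, their products with $\Pi_S^N$ converge in norm. By (D1) these products are equicontinuous in $g$, so the convergence is uniform on $G$. Hence
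\begin{equation}\label{eq:limit}
\sup_{g\in G}\big\|(1-\cG_g^\infty)^k\,\Pi_S^N\big\|\geq\eta\qquad\text{for every }k .
\end{equation}

\emph{Step 3: Use of the geometric condition.} By \eqref{eq:FinN}, the submanifold $gN$ contains the maximal flat $gF_0$. Condition (i) gives $b_g\neq0$, and therefore $b_g^\sharp\neq0$. By Lemma \ref{lem:ucp}, the operator $\cG^\infty_g$ is injective.

Since $0\leq\cG_g^\infty\leq1$, the spectral theorem shows that $(1-\cG_g^\infty)^k\to0$ strongly. The continuous functions $g\mapsto\|(1-\cG_g^\infty)^k\Pi_S^N\|$ thus decrease to zero pointwise on the compact group $G$. By Dini's theorem they converge uniformly, which contradicts \eqref{eq:limit}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\emph{(i) implies (ii).} Fix $T>0$. We prove by induction on $s$ that $\gamma_s>0$.

For $s=0$, let $u\in\cH_\nu$. Applying \eqref{eq:low} with $z=\nu$, $R=1$ and $\eps=1/2$ gives $\|u\|^2\leq2C\ip{\cG u}u$, with $C$ independent of $\nu$.

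Suppose that $\gamma_{s-1}>0$, and let $R'$ be given by Proposition \ref{prop:weak}. Apply \eqref{eq:low} with $z=z_\Gamma$, $R=R'$ and $\eps=1/4$, and insert the result in \eqref{eq:weak}. For every $u$ with spectrum in an affine subspace $\Gamma$ of dimension $s$, we get
\[
\|u\|^2\leq\Big(\frac2{\gamma_{s-1}}+2C\Big)\ip{\cG u}u+\frac12\|u\|^2 .
\]
The constant does not depend on $\Gamma$, so $\gamma_s>0$. The case $s=r$ is \eqref{eq:obs}.

\medskip

\emph{(ii) implies (iii).} This is immediate.

\medskip

\emph{(iii) implies (i).} Suppose that $b$ vanishes on a maximal flat, and let $T>0$ be arbitrary. After applying an isometry, we may assume that this flat is $F_0$. Take $\Theta=\emptyset$, so that $N=F_0$ by \eqref{eq:FinN}. Let $\mu_n=n\kappa$, where $\kappa\in\Lambda$ lies in the interior of $\fa^+$.

The functions $u_n=J_n1=e_{\mu_n}/\|e_{\mu_n}\|$ have norm one. Since $b|_N=0$, we have $\cG_{\mathrm{id},\xi_n}=0$, and \eqref{eq:transJ} with $S=\{0\}$ gives $\cG u_n\to0$. Thus \eqref{eq:obs} fails. \qed

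\end{document}
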